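\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The Stein--Wainger theorem for variable polynomial curves]{The Stein--Wainger theorem for variable polynomial curves and surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B20; Secondary 42B25, 44A12, 14P10}

\begin{abstract}
Stein and Wainger showed that the Hilbert transform along a polynomial curve has a bound depending only on the degree. We prove that this holds without translation invariance. Let $\Gamma:\R^n\times\R^k\to\R^n$ be any polynomial map with $\Gamma(x,0)=x$, of degree $d$ in $t$, and let $K$ be a Calder\'on--Zygmund kernel. Then
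$$f\mapsto p.v.\int_{\R^k}f(\Gamma(x,t))K(t)\,dt$$
and the corresponding maximal function are bounded on $L^p(\R^n)$ for $nd<p<\infty$, uniformly in the coefficients of $\Gamma$. This range is sharp. If $\det D_x\Gamma\equiv1$, the bounds hold for all $1<p<\infty$. No curvature, group structure or localization is needed, and the dependence on $x$ may be semialgebraic.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma:\R^n\times\R^k\to\R^n$ be a map of the form
\begin{equation}\label{Gamma}
\Gamma(x,t)=x+\sum_{1\le|\alpha|\le d}t^\alpha v_\alpha(x).
\end{equation}
Let $K\in C^1(\R^k\setminus\{0\})$ satisfy $|K(t)|\le|t|^{-k}$ and $|\nabla K(t)|\le|t|^{-k-1}$, and have integral zero over every annulus centered at the origin. We study the operators
$$A_rf(x)=r^{-k}\int_{|t|\le r}f(\Gamma(x,t))\,dt,\qquad Mf=\sup_{r>0}A_r|f|,$$
$$T^\sharp f(x)=\sup_{0<\epsilon<R}\bigg|\int_{\epsilon<|t|\le R}f(\Gamma(x,t))K(t)\,dt\bigg|.$$
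The question is whether, for polynomial $v_\alpha$, their $L^p$ norms can be bounded in terms of the degrees and dimensions alone.

When the $v_\alpha$ are constant, $k=1$ and $K(t)=1/t$, the Fourier multiplier of the singular integral has the form $p.v.\int e^{iP(t)}dt/t$ with $\deg P\le d$. Stein and Wainger \cite{SW1} bounded this integral independently of the coefficients of $P$. Parissis \cite{Pa} proved that the best bound is of order $\log d$, as Carbery, Wainger and Wright had conjectured. The uniform $L^p$ theory for constant $v_\alpha$ is classical \cite{SW2,S2}. Its extension to nilpotent groups is due to Christ \cite{Ch} and to Ricci and Stein \cite{RS}. In these settings one can lift to a single model which has dilations.

For general $\Gamma$ the known theory is local. Christ, Nagel, Stein and Wainger \cite{CNSW} treated smooth $\Gamma$ under a curvature condition. Stein and Street \cite{SS} removed that condition for real analytic $\Gamma$, extending Bourgain's theorem \cite{Bo} on planar vector fields. In these results $x$ and $t$ lie in small neighborhoods, and both the neighborhoods and the bounds depend on $\Gamma$. The recent preprints \cite{OA,Lo} on the conjectures of Stein and Zygmund give uniform bounds for $\Gamma=x+tv(x)$ when $v$ is a Lipschitz unit field in the plane and $|t|$ is restricted by the reciprocal of its Lipschitz constant.

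The global problem was taken up by Carbery, Ricci and Wright \cite{CRW1}, who obtained uniform bounds for $n=k=1$ and $p>d$. On the line one can even take a supremum over all polynomials of degree $d$. For $n\ge2$ Nikodym sets rule this out, and the sequel \cite{CRW2} deals with convolution operators and with suprema over special classes of polynomials. To our knowledge the problem has remained open for every $n\ge2$. We solve it here.

As in \cite{Pa}, a sublevel set estimate for polynomials is a basic source of uniformity. We use it in the following form, due to Brudnyi and Ganzburg \cite{BG}.

\begin{proposition}[Remez inequality]\label{remez}
Let $h\neq0$ be a polynomial on $\R^m$ of degree at most $\mu$, where $\mu\ge1$, and let $I$ be a ball or a cube. Then
$$\big|\{t\in I:|h(t)|\le\eta\max_I|h|\}\big|\le4m\,\eta^{1/\mu}|I|,\qquad\eta>0.$$
\end{proposition}

A semialgebraic set has \emph{complexity} at most $D$ if it is a Boolean combination of at most $D$ sets $\{P>0\}$ with $\deg P\le D$. The complexity of a map is that of its graph. For polynomial maps it is bounded in terms of the degree and the dimensions. If the $v_\alpha$ are semialgebraic, then
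$$J(x,t)=\det D_x\Gamma(x,t)$$
exists for almost every $x$. It is a polynomial in $t$ of degree at most $nd$, and $J(x,0)=1$.

\begin{theorem*}
Let $\Gamma$ be as in \eqref{Gamma}, where the maps $v_\alpha:\R^n\to\R^n$ are semialgebraic of complexity at most $D$. The following hold with constants $C$ that depend only on $n,k,d,D$ and the Lebesgue exponents.
\begin{enumerate}
\item[(i)] For $nd<p<\infty$,
\begin{equation}\label{main}
\|Mf\|_p+\|T^\sharp f\|_p\le C\|f\|_p.
\end{equation}
There are a polynomial $\Gamma$ and a kernel $K$ for which both operators are unbounded for every $p\le nd$.
\item[(ii)] If $J(x,\cdot)$ has degree at most $\mu$ for almost every $x$, then \eqref{main} holds for $1+\mu<p<\infty$. In particular it holds for $1<p<\infty$ if $J\equiv1$.
\item[(iii)] Whenever $1\le q<p<\infty$,
$$\|Mf\|_p+\|T^\sharp f\|_p\le C\Big(1+\sup_{r>0}\|A_r\|_{L^q\to L^q}\Big)\|f\|_p.$$
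\end{enumerate}
\end{theorem*}

Since $|A_rf|\le Mf$, part (iii) says that, up to the endpoint, the only obstructions to the boundedness of $M$ are those seen at a single scale.

\begin{remark}
Take $\Gamma=x+tv(x)$, with $v$ any polynomial or semialgebraic vector field on $\R^n$. By (i), the untruncated Hilbert transform and maximal function along $v$ are bounded for $n<p<\infty$, with a bound depending only on $n$, $p$ and the complexity of $v$. The field need not be continuous. Part (ii) gives all $1<p<\infty$ for polynomial surfaces in nilpotent groups, for $\Gamma=\gamma(t)x$ with $\gamma$ a polynomial map into $SL_n(\R)$ and $\gamma(0)=I$, and for compositions of polynomial shears. We do not determine the growth of $C$ with the degree. By \cite{Pa} it is at least logarithmic.
\end{remark}

The main new tool is Proposition \ref{testing}. It says that the range of a semialgebraic Radon transform is almost invariant under a map as soon as semialgebraic sets are almost invariant under it. Its proof iterates $TT^*$, as in \cite{Ch,CNSW}, but uses neither commutators nor Carnot--Carath\'eodory balls. Instead it builds adapted coordinates one at a time. In Section \ref{reduction} we use it to reduce the Theorem to a statement about positive contractions. These generate a diffusion semigroup, which supplies the Littlewood--Paley theory needed in Section \ref{upper}.

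\begin{notation}
A set or map is \emph{tame} if it is semialgebraic, with complexity bounded in terms of the dimensions, degrees and complexities of the given data. Real numbers in its definition, such as scales, are unrestricted. The word \emph{bounded}, applied to a degree or a cardinality, has the same meaning. The positive constants $C,c$ depend only on such bounds and on the Lebesgue exponents, and may vary between occurrences. Norms without a subscript are $L^2$ norms or $L^2$ operator norms.
\end{notation}

\section{The sharpness of the ranges in the Theorem}\label{sharp}

Let $f$ be the characteristic function of the unit ball, and let $K(t)=c\,t_1|t|^{-k-1}$. Take $\Gamma(x,t)=(1-t_1)^dx$. Then $f(\Gamma(x,t))=1$ exactly when $|1-t_1|\le|x|^{-1/d}$. For large $x$, both $Mf(x)$ and $T^\sharp f(x)$ are therefore at least $c|x|^{-1/d}$. So they are not in $L^p$ when $p\le nd$.

Next take $k=1$ and $\Gamma(x,t)=x-tx/|x|$. Here $J=(1-t/|x|)^{n-1}$, so $\mu=n-1$. Both $Mf(x)$ and $T^\sharp f(x)$ are at least $c/|x|$ for large $x$. Thus \eqref{main} can fail for all $p\le1+\mu$.

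\section{Semialgebraic functions on small cubes}

We use the following standard facts; see \cite{BCR}. Anything defined from tame objects by a first order formula of bounded length is tame. A tame set has a bounded number of connected components, and these are tame. The boundary of a tame set, and the set of discontinuities of a tame function, lie in the zero set of a nonzero polynomial of bounded degree.

In particular a tame local diffeomorphism has fibers of bounded cardinality. Ordering each fiber lexicographically, we can split its domain into a bounded number of tame sets on which it is injective.

A tame function $g$ on $\R^m$ satisfies a nontrivial squarefree polynomial equation
\begin{equation}\label{algebraic}
\sum_ia_i(x)g(x)^i=0
\end{equation}
of bounded degree. Multiply together its discriminant, the nonzero $a_i$, and a nonzero polynomial vanishing at the discontinuities of $g$. We call the product $\Delta$ a \emph{singular polynomial} for $g$. Off its zero set, $g$ is real analytic, and it continues analytically along every path in $\C^m\setminus\{\Delta=0\}$.

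Suppose that a continuous function $g$ satisfies \eqref{algebraic} on a connected set $S\subset\C^m$. Suppose also that on $S$ each nonzero $a_i$ has no zeros and varies in modulus by a factor at most $\kappa$. Then
\begin{equation}\label{harnack}
\sup_S|g|\le(C\kappa)^C\inf_S|g|.
\end{equation}
Indeed, wherever $g\ne0$ the two largest terms of \eqref{algebraic} are comparable. Hence $|g|$ is either zero or within a factor $C\kappa^2$ of one of a bounded number of positive constants. Since the range of $|g|$ is connected, \eqref{harnack} follows.

Call $g$ \emph{regular} on a closed cube $I$ if it is tame on $I$ and extends holomorphically to the concentric complex ball of radius $10\diam I$. Derivatives of regular functions are regular, and so are linear combinations of a bounded number of them.

\begin{lemma}\label{regular}
If $g\not\equiv0$ is regular on $I$, then
$$\big|\{s\in I:|g(s)|\le\eta\max_I|g|\}\big|\le C\eta^c|I|,\qquad\max_I|\nabla g|\le\frac{C}{\diam I}\max_I|g|.$$
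\end{lemma}

Inequalities of this kind are well known; see \cite{RY,Br}. A short proof is included at the end of the paper.

\begin{lemma}\label{cubes}
Let $g(y,s)$ be tame on $\R^n\times\R^m$. Divide $[0,1]^m$ into cubes of side $\delta$, where $1/\delta$ is an integer. One can declare some of these cubes \emph{good for $y$} in such a way that:
\begin{enumerate}
\item[(i)] for each cube, the set of $y$ for which it is good is tame;
\item[(ii)] for almost every $y$, the other cubes have total measure at most $C\delta^c$;
\item[(iii)] if $R$ is good for $y$, then $g(y,\cdot)$ is regular on $R$, and on $R$ we have
$$\max|g(y,\cdot)|\le C\min|g(y,\cdot)|,\qquad|\nabla_sg|\le C\delta^{-1/2}|g|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be a singular polynomial for $g$. Call $R$ good for $y$ if $\Delta(y,\cdot)$ has no zero in the concentric complex ball of radius $40\sqrt{m\delta}$. Then (i) is clear. On the other cubes $|\Delta(y,\cdot)|\le C\sqrt\delta\max_{[0,1]^m}|\Delta(y,\cdot)|$. So Proposition \ref{remez} gives (ii) whenever $\Delta(y,\cdot)\not\equiv0$.

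If $R$ is good, $g(y,\cdot)$ extends holomorphically to the ball. A polynomial of bounded degree with no zero in a ball has modulus constant up to a factor $C$ on the half ball, as one sees by factoring it on lines through the center. Thus \eqref{harnack} applies on the half ball, and Cauchy's estimate completes the proof of (iii).
\end{proof}

The lemma applies to a bounded number of functions at once. Functions defined on a tame subset are always extended by zero.

\section{The smoothing estimate}

Let $\Lambda\ge2$. By a \emph{transform with constant $\Lambda$} we mean an operator
$$Bf(x)=\int\one_Z(x,t)\,a(x,t)f(y(x,t))\,dt$$
given by the following data. The sets $Z,Z'\subset\R^n\times(0,1)^m$ are open and tame. The map
$$\Phi:Z\to Z',\qquad(x,t)\mapsto(y,s),$$
is a tame diffeomorphism with $\Lambda^{-1}\le|\det D\Phi|\le\Lambda$. The amplitude $a$ is real and tame, and $|a|\le\Lambda$. We write $B^+$ for the operator with amplitude $1$.

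We regard $(x,t)$ and $(y,s)$ as two coordinate systems on $Z$. In the second one,
$$B^*g(y)=\int b(y,s)g(x(y,s))\,ds,$$
where $b$ is tame, vanishes off $Z'$, and satisfies $|b|\le\Lambda^2$. So $B^*$ is also a transform. Restricting $B$ to a tame subset of $Z$ gives a transform, since the boundary of the subset is null.

Suppose that a subset of $Z$ has sections of measure at most $\delta$, either for almost every fixed $x$ or for almost every fixed $y$. By Schur's test, the part of $B$ over this subset has norm at most $\Lambda^2\delta^{1/2}$. This will bound the cost of all the sets that we discard.

Let $Ug=w\cdot(g\circ\Theta)$ be a contraction of $L^2(\R^n)$, where $w\ge0$ and $\Theta:\R^n\to\R^n$ are measurable. For $\sigma>0$ and $E\subset\R^n$ put
$$\Bad(E)=\{x:|w(x)-1|>\sigma\ \text{ or }\ \one_E(\Theta x)\ne\one_E(x)\}.$$

\begin{proposition}\label{testing}
There are $D',C,c$, depending only on $n$, $m$ and the complexity of the data of $B$, with the following property. If
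\begin{equation}\label{test}
\|\one_{\Bad(E)}B^+\|\le\sigma
\end{equation}
for every semialgebraic $E\subset\R^n$ of complexity at most $D'$, then
$$\|(U-I)B\|\le C\Lambda^C\sigma^c.$$
\end{proposition}

\begin{proof}
We may assume $\sigma<1$. Say that $B$ has \emph{level $l$}, where $0\le l\le n$, if on all of $Z'$ the matrix $D_sx(y,s)$ has rank $n$ and
$$x_i(y,s)=s_i\qquad(1\le i\le l).$$

It suffices to treat transforms of level $0$. To see this, compose $B$ on the right with the average $f\mapsto\int_{(0,1)^n}f(\cdot+\eta\theta)\,d\theta$. The result is a transform with diffeomorphism $(x,t,\theta)\mapsto(y+\eta\theta,s,\theta)$. It has level $0$, because $(y,s)\mapsto x$ is a submersion, and it satisfies \eqref{test}. Its constant and complexity are bounded independently of $\eta$, and it tends strongly to $B$ as $\eta\to0$. We now use downward induction on the level, for all $m$ and all complexities at once.

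\smallskip
\emph{Level $n$.} Here $s=(x,s')$ and
$$Bf(x)=\iint b(y,x,s')f(y)\,dy\,ds'.$$
Apply Lemma \ref{cubes} to $b$. Replace $b(y,\cdot)$ by its central value on each good cube, and by zero on the other cubes. The resulting operator $B_0$ satisfies $\|B-B_0\|\le C\Lambda^C\delta^c$.

Let $\|f\|=1$, $g=Bf$ and $g_0=B_0f$. Then $g_0$ is a linear combination of the characteristic functions of the $\delta^{-n}$ grid cubes $Q\subset[0,1]^n$. Let $X$ be the complement of $\bigcup_Q\Bad(Q)$. On $X$ we have $g_0\circ\Theta=g_0$ and $|w-1|\le\sigma$. Off $X$, the function $g$ is small by \eqref{test}. Hence
$$\epsilon:=\|\one_XUg-g\|\le2\|g-g_0\|+\sigma\|g_0\|+\|\one_{X^c}g\|\le C\Lambda^C(\delta^c+\delta^{-n}\sigma).$$
Since $U$ is a contraction,
$$\|\one_{X^c}Ug\|^2\le\|g\|^2-\|\one_XUg\|^2\le2\epsilon\|g\|.$$
Taking $\delta$ comparable to $\sigma^{1/(2n)}$ settles this case.

\smallskip
Now let $B$ have level $l<n$, and assume the result for level $l+1$. Write $s=(s_1,\dots,s_l,s')$ and $h(y,s)=x_{l+1}(y,s)$. The rank condition gives $\nabla_{s'}h\ne0$ on $Z'$. We use three small parameters $\delta_1,\delta_2,\delta_3$. They affect the number of pieces into which $B$ is cut, but not the complexity of any one piece.

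\smallskip
\emph{Step 1: making $h$ regular.} Apply Lemma \ref{cubes}, with $\delta=\delta_1$, to $\one_{Z'}$, $h$ and the $\partial_{y_i}h$. Discarding the cubes which are not good costs $C\Lambda^C\delta_1^c$. There remain at most $\delta_1^{-m}$ pieces of the form
$$Z_1=\{(y,s)\in Z':s\in R,\ R\text{ is good for }y\}.$$
Fix one of them. For a point $z\in Z_1$, with coordinates $(x,t)$ and $(y,s)$, we have $\{y\}\times R\subset Z'$. So we may define
$$G(z,\tilde s)=\big(\nabla_{s'}h(y,\tilde s),\ \nabla_yh(y,\tilde s)\,D_ty(x,t)\big),\qquad\omega(z)=\max_{\tilde s\in R}|G(z,\tilde s)|.$$
The components of $G(z,\cdot)$ are regular on $R$. The function $\omega$ is tame and positive on $Z_1$.

By the gradient bound in Lemma \ref{regular}, there is a set $\mathcal N\subset R$ of bounded cardinality such that
\begin{equation}\label{norming}
\max_R|h(y,\cdot)-h(y_0,\cdot)|\le2\max_{\mathcal N}|h(y,\cdot)-h(y_0,\cdot)|
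\end{equation}
whenever $R$ is good for both $y$ and $y_0$. Put $\mathbf h(y)=(h(y,\tilde s))_{\tilde s\in\mathcal N}$.

\smallskip
\emph{Step 2: cutting into cells.} Apply Lemma \ref{cubes}, with $\delta=\delta_2$, to $\omega$ in each of the two coordinate systems. At a cost $C\Lambda^C\delta_2^c$ we are left with at most $\delta_2^{-2m}$ pieces. In each of them $t$ lies in a fixed cube which is good for $x$, and $s$ lies in a fixed cube which is good for $y$. Fix such a piece $Z_2$, and call its transform $B_2$.

Two points of $Z_2$ with the same $x$, or with the same $y$, have comparable values of $\omega$. If they have the same $x$, the whole cube of $t$ lies in $Z_1$, since $\omega$ is positive on it. On this cube $|D_t\mathbf h(y(x,t))|\le C\omega$, by the definition of $\omega$. Thus the values of $\mathbf h$ at the two points differ by at most $C\omega$.

For $\nu=(i,e)\in\Z\times\Z^{\mathcal N}$ define the tame cell
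$$Z_\nu=\big\{z\in Z_2:2^i\le\omega(z)<2^{i+1},\ \ 2^{-i}\mathbf h(y)\in e+[0,1)^{\mathcal N}\big\}.$$
Let $B_\nu$ be its transform, and let $X_\nu,Y_\nu$ be its projections to $x$ and to $y$. By the previous paragraph, each of the families $\{X_\nu\}$ and $\{Y_\nu\}$ has bounded overlap. The function $(U-I)B_\nu f$ depends only on $f\one_{Y_\nu}$ and vanishes off $X_\nu\cup\Theta^{-1}X_\nu$. Therefore
\begin{equation}\label{cells}
\|(U-I)B_2\|^2\le C\sup_\nu\|(U-I)B_\nu\|^2\le C\sup_\nu\|(U-I)B_\nu B_\nu^*\|.
\end{equation}

\smallskip
\emph{Step 3: a new coordinate.} Fix a cell $Z_\nu$ and a point $(y_0,s_0)$ in it. On the cell, $|\nabla_{s'}h(y,\cdot)|\le2^{i+1}$ throughout $R$. Together with \eqref{norming}, this gives
$$|x_{l+1}-h(y_0,x_1,\dots,x_l,s_0')|\le C2^i\quad\text{on }Z_\nu.$$
So, for a suitable constant $C_1$, the function
$$\xi(x)=\frac12+\frac{x_{l+1}-h(y_0,x_1,\dots,x_l,s_0')}{C_12^i}$$
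takes values in $(0,1)$ on $X_\nu$. Let $\Xi$ be the map which replaces the coordinate $x_{l+1}$ by $\xi(x)$. It is a tame bijection of $\R^n$ which multiplies Lebesgue measure by a constant. Conjugating by $\Xi$ thus preserves operator norms, the form of $U$, and the constant of a transform.

\smallskip
\emph{Step 4: raising the level.} The operator $B_\nu B_\nu^*$ is a transform with constant $\Lambda^3$. Its points are the pairs $z,z^*\in Z_\nu$ with the same $y$, and its diffeomorphism is
$$(x;t,s^*)\mapsto(y;s,s^*)\mapsto(x^*;s,t^*).$$
In the last coordinates $x=x(y(x^*,t^*),s)$. So this transform has level $l$, and the gradient of $x_{l+1}$ in the variables $(s',t^*)$ is exactly $G(z^*,s)$.

For fixed $z^*$, Lemma \ref{regular} shows that $|G(z^*,s)|\ge\delta_32^i$ outside a set of $s\in R$ of measure at most $C\delta_3^c$. Discard that set, at a cost $C\Lambda^C\delta_3^c$, and conjugate by $\Xi$. At each remaining point, the derivative of $\xi$ with respect to one of the variables $(s',t^*)$ has modulus between $c\delta_3$ and $C$. We split into a bounded number of tame pieces, on each of which this variable is fixed and the substitution replacing it by $\xi$ is injective. We make this substitution and list $\xi$ as the $(l+1)$-st parameter. Each piece becomes a transform of level $l+1$, with constant at most $C\Lambda^3/\delta_3$.

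Before conjugation, the positive operator of each piece is dominated by $\Lambda B^+(B^+)^*$. Preimages of tame sets under $\Xi$ are tame. Hence, if $D'$ is large enough, the pieces satisfy \eqref{test} for the conjugated $U$, with $\Lambda^2\sigma$ in place of $\sigma$. The induction hypothesis and \eqref{cells} now give
$$\|(U-I)B\|\le C\Lambda^C\Big[\delta_1^c+\delta_1^{-m}\Big(\delta_2^c+\delta_2^{-2m}\big(\delta_3^c+\delta_3^{-C}\sigma^c\big)^{1/2}\Big)\Big].$$
Choose $\delta_3$, then $\delta_2$, then $\delta_1$ comparable to powers of $\sigma$ with sufficiently small positive exponents. This completes the induction.
\end{proof}

\section{The reduction to contractions}\label{reduction}

We return to $\Gamma$. The plan is to find a weight $0\le w\le1$ such that the operators $f\mapsto w(\cdot,t)f(\Gamma(\cdot,t))$ are contractions to which Proposition \ref{testing} applies, while the part carrying the weight $1-w$ can be estimated without cancellation. Fix $1\le q<p<\infty$ and assume that
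$$N=1+\sup_{r>0}\|A_r\|_{L^q\to L^q}<\infty.$$

Let $\Delta$ be the product of singular polynomials for the components of the $v_\alpha$. Where $\Delta(x)J(x,t)\ne0$, the map $(x,t)\mapsto(\Gamma(x,t),t)$ is a local diffeomorphism. So there is a nonzero polynomial
$$\Pi(x,t)=\sum_\beta\Pi_\beta(x)t^\beta$$
of bounded degree such that this map is a diffeomorphism onto its image on each connected component of $\{\Pi\ne0\}$. We call the inverse maps $x(y,t)$ the \emph{branches}. There is a bounded number of them. Put
$$V(x,t)=\operatorname{adj}(D_x\Gamma)\,(t\cdot\nabla_t)\Gamma.$$
This is a polynomial in $t$ with $V(x,0)=0$. For every branch and every smooth function $P$ on $\R^n$, the chain rule gives
\begin{equation}\label{transport}
(t\cdot\nabla_t)\,x(y,t)=-V/J,\qquad J\,t\cdot\nabla_t(P\circ\Gamma)=V\cdot\nabla_x(P\circ\Gamma).
\end{equation}

Fix a scale $r$, and consider sets $E\subset\R^n\times\{|t|\le r\}$. The \emph{$x$-sections} of $E$ are the sets $\{t:(x,t)\in E\}$. Its \emph{$y$-sections} are the sets
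$$E^y=\{t:(x(y,t),t)\in E\text{ for some branch}\}.$$
We say that $E$ is \emph{$\delta$-thin} at scale $r$ if, up to a null set, it is covered by three sets: one whose $x$-sections have measure at most $\delta r^k$, one whose $y$-sections have measure at most $\delta r^k$, and $\{|J|\ge1/\delta\}$. A union of a bounded number of $\delta$-thin sets is $C\delta$-thin. Let
$$A_r^Ef(x)=r^{-k}\int\one_E(x,t)f(\Gamma(x,t))\,dt.$$
The next lemma combines bounded multiplicity with the polynomial nature of the Jacobian, an idea familiar from the Kakeya problem; see \cite{KR}.

\begin{lemma}\label{thin}
\textup{(i)} If $\deg_tJ\le\mu$ and $p_1>1+\mu$, then $\|A_r\|_{L^{p_1}\to L^{p_1}}\le C$.

\textup{(ii)} If $E$ is $\delta$-thin, then $\|A_r^E\|_{L^p\to L^p}\le CN\delta^c$. If in addition $J\ge1/2$ on $E$, then $\|A_r^E\|\le C\delta^c$.
\end{lemma}

\begin{proof}
For $f\ge0$, H\"older's inequality gives
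$$(A_r^Ef(x))^{p_1}\le\bigg(r^{-k}\int\one_E\,f(\Gamma)^{p_1}|J|\,dt\bigg)\bigg(r^{-k}\int\one_E\,|J|^{-\frac1{p_1-1}}\,dt\bigg)^{p_1-1}.$$
The integral in $x$ of the first factor is at most $C\int f(y)^{p_1}r^{-k}|E^y|\,dy$. Since $J(x,0)=1$, Proposition \ref{remez} shows that the second factor is bounded when $p_1-1>\mu$. This proves (i).

Now take $p_1>\max(p,2nd+1)$. The first factor gains $\delta$ if the $y$-sections are small. The second gains a power of $\delta$ if $|J|\ge1/\delta$ on $E$, and also, by Cauchy--Schwarz, if the $x$-sections are small. So $A_r^E$ has norm at most $C\delta^c$ on $L^{p_1}$. Interpolate with the $L^q$ bound. If $J\ge1/2$ on $E$, then $A_r^E$ is bounded on $L^1$, and we interpolate with that bound instead.
\end{proof}

Let $F(x,t)=\sum_\beta F_\beta(x)t^\beta$ be either $J$ or $P\circ\Gamma$, where $P$ is a nonzero polynomial of bounded degree. Thus $F_0$ is $1$ or $P$. Define
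$$\rho_F(x)=\min_{\beta\ne0}\bigg|\frac{F_0(x)}{F_\beta(x)}\bigg|^{1/|\beta|}\in(0,\infty]$$
where $\Delta(x)F_0(x)\ne0$, and $\rho_F=0$ on the remaining null set. Then
\begin{equation}\label{slow}
|F(x,t)-F_0(x)|\le C\frac{|t|}{\rho_F(x)}|F_0(x)|\qquad(t\in\C^k,\ |t|\le\rho_F(x)).
\end{equation}
Let $\mathcal F$ consist of $J$, $\Delta\circ\Gamma$, and the $\Pi_\beta\circ\Gamma$ with $\Pi_\beta\not\equiv0$. Put
$$\rho=c_0\min_{F\in\mathcal F}\rho_F.$$
Here $c_0\le1$ is so small that $|J-1|\le1/2$ and $\Delta(\Gamma(x,t))\ne0$ for all complex $t$ with $|t|\le40\sqrt k\,\rho(x)$, whenever $\rho(x)>0$.

\begin{lemma}\label{generic}
Let $F$ be $J$ or $P\circ\Gamma$, as above, and let $\lambda\ge1$. The following sets are $C\lambda^{-c}$-thin at scale $r$:
\begin{enumerate}
\item[(i)] $\{(x,t):|t|\le r,\ \rho_F(x)\le r/\lambda\}$;
\item[(ii)] $\{(x,t):|t|\le r\le2\rho(x),\ \rho_F(\Gamma(x,t))\le r/\lambda\}$.
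\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is large.

(i) First let $F=J$. If $\rho_J(x)\le r/\lambda$, then $\max_{|t|\le r}|J(x,t)|\ge c\lambda$. By Proposition \ref{remez}, $|J(x,t)|\ge\sqrt\lambda$ outside a set of $t$ of measure $C\lambda^{-c}r^k$. This proves (i) for $J$.

Next we claim that, for every tame function $\phi$ on $\R^n$, the set of $(x,t)$ with $|t|\le r$ and
\begin{equation}\label{fast}
\max_{|t'|\le r}|V(x,t')\cdot\nabla\phi(x)|>\lambda|\phi(x)|
\end{equation}
is $C\lambda^{-c}$-thin. Its part where $|V(x,t)\cdot\nabla\phi|\le\lambda^{2/3}|\phi|$ has small $x$-sections, by Proposition \ref{remez}. Its part where $|J|\ge\lambda^{1/3}$ is thin by definition. On the rest, \eqref{transport} gives
$$\big|t\cdot\nabla_t[\phi(x(y,t))]\big|>\lambda^{1/3}|\phi(x(y,t))|.$$
Apply Lemma \ref{cubes} to $\phi(x(y,t))$, with $[-r,r]^k$ rescaled to the unit cube and $\delta$ a large multiple of $\lambda^{-2/3}$. The last inequality cannot hold on a good cube. So this part has small $y$-sections, and the claim follows.

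Now let $F=P\circ\Gamma$. After discarding a thin set, we may assume that $\rho_J(x)>r/\lambda$ and that \eqref{fast} fails for every $\phi=F_\beta$. Let $r_1=\epsilon r/\lambda$, with $\epsilon$ a small constant. For $|t|\le r_1$ we have $J\ge1/2$. We also have $|V\cdot\nabla F_\beta|\le C\epsilon|F_\beta|$, because $V\cdot\nabla F_\beta$ is a polynomial in $t$ which vanishes at $0$. By \eqref{transport} and the equivalence of norms on polynomials,
$$\sum_{\beta\ne0}|F_\beta|r_1^{|\beta|}\le C\max_{|t|\le r_1}|t\cdot\nabla_tF|\le C\epsilon\sum_\beta|F_\beta|r_1^{|\beta|}.$$
If $C\epsilon\le1/2$, this gives $\rho_F(x)\ge r_1$. Replacing $\lambda$ by $\epsilon\lambda/2$ proves (i).

(ii) Let $\kappa\ge1$ and $S=\{\rho_F\le r/\kappa\}$. Let $P_S$ be a nonzero polynomial of bounded degree vanishing on $\partial S$. By (i), after discarding a $C\kappa^{-c}$-thin set, we may assume that $x\notin S$ and $\rho_{P_S\circ\Gamma}(x)>r/\kappa$. Then \eqref{slow} shows that $\Gamma(x,t)\notin S$ for $|t|\le cr/\kappa$. Put $I=[-r,r]^k$ and $\mathfrak m=\max_I|F_0(\Gamma(x,\cdot))|$. For $\beta\ne0$ we get
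\begin{equation}\label{smallcube}
|F_\beta(\Gamma(x,t))|(r/\kappa)^{|\beta|}\le\mathfrak m\qquad(|t|\le cr/\kappa).
\end{equation}

Each $F_\beta$ is a polynomial in $x$, the $v_\alpha$ and their first derivatives. So it continues analytically along paths in $\{\Delta\ne0\}$. Since $r\le2\rho(x)$, the choice of $c_0$ and the monodromy theorem show that $F_\beta(\Gamma(x,\cdot))$ is regular on $I$. By Lemma \ref{regular}, inequality \eqref{smallcube} then holds on all of $I$ with $C\kappa^C\mathfrak m$ on the right. By the same lemma, $|F_0(\Gamma(x,t))|\ge\mathfrak m/\kappa$ outside a set of $t$ of measure $C\kappa^{-c}r^k$. For all other $t\in I$ it follows that $\rho_F(\Gamma(x,t))\ge c\kappa^{-C}r$. Take for $\kappa$ a small power of $\lambda$.
\end{proof}

Let $\G$ be the tame set of those $(x,t)$ with $0<|t|\le\rho(x)$ for which $(x,t)$ and $(\Gamma(x,t),t)$ lie in the same component of $\{\Pi\ne0\}$. The map $(x,t)\mapsto(\Gamma(x,t),t)$ is injective on $\G$, since the image point determines the component. Define
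$$w=\one_\G\min(1,J),\qquad U_tf(x)=w(x,t)f(\Gamma(x,t)).$$
Each $U_t$ is positive and is a contraction on both $L^1$ and $L^\infty$. Let $\Sigma_j=\{t:2^{j-1}<|t|\le2^j\}$.

\begin{proposition}\label{smoothing}
Let $S=2^{-jk}\int_{\Sigma_j}\psi(t)U_t\,dt$, where $|\psi|+2^j|\nabla\psi|\le1$ on $\Sigma_j$. Then, for almost every $u\in\R^k$,
$$\|(U_u-I)S\|+\|(U_u-I)S^*\|\le C(2^{-j}|u|)^c.$$
\end{proposition}

\begin{proof}
Put $r=2^j$ and $\lambda=(r/|u|)^{1/2}$. We may assume that $\lambda$ is large and that $\Pi(\cdot,u)\not\equiv0$. Up to a uniform error $C\delta$, the function $\psi$ is a combination of $C\delta^{-k}$ characteristic functions of cubes, with bounded coefficients. Since $\delta$ can be taken to be a small power of $1/\lambda$, it suffices to prove the estimate when $\psi$ is one such characteristic function.

After rescaling $t$, both $S$ and $S^*$ are then transforms with bounded constant. Their diffeomorphisms are $(x,t)\mapsto(\Gamma(x,t),t)$, on a tame subset of $\G\cap\{t\in\Sigma_j\}$, and its inverse. We verify \eqref{test} for $U=U_u$.

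Let $E$ have complexity at most $D'$, and let $P_E$ be a nonzero polynomial of bounded degree vanishing on $\partial E$. Enlarge $\mathcal F$ by the two functions $P\circ\Gamma$ with $P=P_E$ and $P=\Pi(\cdot,u)$. Suppose that $\rho_F(x)>r/\lambda=\lambda|u|$ for every $F$ in the enlarged list. Then $|u|\le\rho(x)$. By \eqref{slow}, the path $\Gamma(x,\theta u)$, $0\le\theta\le1$, avoids the zeros of $P_E$ and of $\Pi(\cdot,u)$. Hence
$$(x,u)\in\G,\qquad|w(x,u)-1|\le C/\lambda,\qquad\one_E(\Gamma(x,u))=\one_E(x).$$
So if $\sigma\ge C/\lambda$, then $\Bad(E)$ lies in the union of the sets $\{\rho_F\le r/\lambda\}$.

On $\G\cap\{t\in\Sigma_j\}$ we have $r\le2\rho(x)$ and $1/2\le J\le2$. By Lemma \ref{generic}, the subsets where $x\in\Bad(E)$ and where $\Gamma(x,t)\in\Bad(E)$ are both $C\lambda^{-c}$-thin. Lemma \ref{thin}(ii) now gives \eqref{test} for $S$ and for $S^*$ respectively, with $\sigma=C\lambda^{-c}$. Apply Proposition \ref{testing}.
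\end{proof}

It remains to estimate the part with weight $1-w$. For this we need to count the scales at which a given point $y$ contributes.

\begin{lemma}\label{scales}
Let $O\subset\R^k\setminus\{0\}$ be open and tame, and let $0<\epsilon\le1/4$. Suppose that a tame $C^1$ function $g:O\to[1,2]$ satisfies $|t\cdot\nabla g|\ge\epsilon$. Let $O_\epsilon$ be the set of $t\in O$ such that the ball of radius $\epsilon|t|$ about $t$ lies in $O$. Then $O_\epsilon$ meets at most $C\log(1/\epsilon)$ of the annuli $\Sigma_j$.
\end{lemma}

\begin{proof}
A ray from the origin meets $O$ in a bounded number of intervals. On each of them $g$ is monotone, so each has logarithmic length at most $1/\epsilon$. Thus $\int_O|t|^{-k}dt\le C/\epsilon$, and $O_\epsilon$ meets at most $C\epsilon^{-k-1}$ annuli.

This crude bound improves itself. The set $\{|t|:t\in O_\epsilon\}$ is a union of a bounded number of intervals. Let $\varphi(\epsilon)$ be the supremum of $r_2/r_1$ over all intervals $[r_1,r_2]$ in this set, and over all pairs $(O,g)$ of the given complexity which satisfy the hypotheses. We have shown that $\varphi(\epsilon)\le\exp(C\epsilon^{-k-1})$. The pairs are parametrized by the coefficients of their defining polynomials, so $\varphi$ is a semialgebraic function of $\epsilon$. Such functions grow at most polynomially. Hence $\varphi(\epsilon)\le C\epsilon^{-C}$, which proves the lemma.
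\end{proof}

\begin{proposition}\label{remainder}
The operator
$$\mathcal Rf(x)=\int_{\R^k}(1-w(x,t))\,|f(\Gamma(x,t))|\,\frac{dt}{|t|^k}$$
satisfies $\|\mathcal Rf\|_p\le CN\|f\|_p$.
\end{proposition}

\begin{proof}
Suppose that $0<|t|\le\rho(x)$ and $(x,t)\notin\G$. Then $\Pi(\Gamma(x,\theta t),t)=0$ for some $\theta\in[0,1]$. Applying \eqref{slow} to the $\Pi_\beta\circ\Gamma$, we obtain
\begin{equation}\label{offG}
|\Pi(x,t)|\le C\frac{|t|}{\rho(x)}\sum_\beta|\Pi_\beta(x)||t|^{|\beta|}.
\end{equation}
On $\G$ we have $1-w\le C|t|/\rho(x)$. In particular $w=1$ almost everywhere on the set where $\rho(x)=\infty$. So we need only consider the sets
$$\Omega_m=\{(x,t):2^m\rho(x)<|t|\le2^{m+1}\rho(x)\},\qquad m\in\Z.$$

Let $\mathcal R_{m,j}$ be the part of $\mathcal R$ over $\Omega_m\cap\{t\in\Sigma_j\}$. We claim that
\begin{equation}\label{decaym}
\|\mathcal R_{m,j}\|_{L^p\to L^p}\le CN2^{-c|m|}.
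\end{equation}
For $m\ge0$ this follows from Lemmas \ref{generic}(i) and \ref{thin}. For $m<0$ we have $1-w\le C2^m$ on $\G$. The part outside $\G$ has $x$-sections of measure at most $C2^{cm}2^{jk}$, by \eqref{offG} and Proposition \ref{remez}. So Lemma \ref{thin} applies again.

Fix $m$. To sum in $j$, consider $\tilde J=J+V\cdot\nabla\rho/\rho$. This is a polynomial in $t$ with $\tilde J(x,0)=1$. On a branch, the function $g(t)=2^{-m}|t|/\rho(x(y,t))$ satisfies $t\cdot\nabla\log g=\tilde J/J$, by \eqref{transport}.

Let $\epsilon=2^{-a}$, where $a\ge2$ is an integer. For each branch and each $y$, let $O$ be the interior of the set of $t$ such that $\rho$ is $C^1$ near $x(y,t)$, the point $(x(y,t),t)$ lies in $\Omega_m$, and $|\tilde J|\ge\epsilon|J|$ there. Lemma \ref{scales} applies to $O$ and $g$. Let $\Omega_{m,a}$ consist of all the points $(x(y,t),t)$ with $t\in O_\epsilon$, and put $\Omega_{m,1}=\emptyset$. These sets increase with $a$.

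At every scale $r$, the set $(\Omega_m\setminus\Omega_{m,a})\cap\{|t|\le r\}$ is $C\epsilon^c$-thin. Indeed, where $|\tilde J|<\epsilon|J|$ we have either $|J|\ge\epsilon^{-1/2}$ or $|\tilde J|\le\epsilon^{1/2}$, and the latter set has small $x$-sections by Proposition \ref{remez}. At almost all of the other points, $t$ is within $\epsilon r$ of $\partial O$. Since $\partial O$ lies in the zero set of a nonzero polynomial of bounded degree, the same proposition shows that these points have small $y$-sections.

In particular the $\Omega_{m,a}$ exhaust $\Omega_m$ up to a null set. Let $\mathcal R_{m,j,a}$ be the part of $\mathcal R_{m,j}$ over $\Omega_{m,a}\setminus\Omega_{m,a-1}$. By \eqref{decaym} and Lemma \ref{thin}, its $L^p$ norm is at most $CN2^{-c|m|-ca}$. For fixed $m$ and $a$, each $x$ is involved for at most three values of $j$. By Lemma \ref{scales}, each $y=\Gamma(x,t)$ is involved for at most $Ca$ values of $j$. Consequently
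$$\Big\|\sum_j\mathcal R_{m,j,a}f\Big\|_p^p\le C\sum_j\|\mathcal R_{m,j,a}f\|_p^p\le Ca\big(N2^{-c|m|-ca}\big)^p\|f\|_p^p.$$
Take $p$-th roots and sum over $m$ and $a$.
\end{proof}

\section{The upper bounds in the Theorem}\label{upper}

Define
$$S_j=\frac1{|\Sigma_j|}\int_{\Sigma_j}U_t\,dt,\qquad T_j=\int_{\Sigma_j}K(t)U_t\,dt.$$

\begin{proposition}\label{LP}
For every $1<p<\infty$,
$$\Big\|\sup_jS_j|f|\Big\|_p+\Big\|\sup_{i<i'}\Big|\sum_{i<j\le i'}T_jf\Big|\Big\|_p\le C\|f\|_p.$$
\end{proposition}

We use two theorems of Stein \cite[Chapters III and IV]{S1}. Let $e^{-\tau L}$ be a strongly continuous semigroup of self-adjoint, positivity preserving operators which are contractions on every $L^p$ and which preserve constants. Then $f\mapsto\sup_\tau|e^{-\tau L}f|$ is bounded on $L^p$ for $1<p<\infty$. So is $\int_0^\infty\beta(\tau)Le^{-\tau L}\,d\tau$, whenever $|\beta|\le1$. The bounds depend only on $p$. The bootstrap below follows \cite{NSW,DR}, and the treatment of truncations follows \cite{DR}.

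\begin{proof}
By monotone convergence we may restrict $j$ to a finite interval, provided that the bounds do not depend on it. Let $\gamma$ be half the exponent in Proposition \ref{smoothing}, and put
$$L=\sum_j2^{-\gamma j}(2I-S_j-S_j^*),\qquad H_i=\exp(-2^{\gamma i}L)\quad(i\in\Z).$$
Then $L$ is a positive multiple of $I-\mathcal P$, where $\mathcal P$ is self-adjoint, positivity preserving, and a contraction on every $L^p$. It need not preserve constants. However, it is the restriction to odd functions of the operator
$$g(x,e)\mapsto\mathcal P[g(\cdot,e)](x)+\tfrac12(1-\mathcal P1(x))\big(g(x,1)+g(x,-1)\big)$$
on $\R^n\times\{\pm1\}$, which has the same properties and does preserve them. So Stein's theorems apply to $L$. For $a>0$ let
$$Q_{j,a}=\exp(-2^{\gamma j}aL)-\exp(-2^{\gamma(j+1)}aL).$$
The multiplier theorem and Khintchine's inequality give, uniformly in $a$,
\begin{equation}\label{square}
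\Big\|\Big(\sum_j|Q_{j,a}f|^2\Big)^{1/2}\Big\|_p\le C\|f\|_p,\qquad1<p<\infty.
\end{equation}

Let $(W_j)$ be any of the four sequences $(T_j)$, $(T_j^*)$, $(S_j-H_j)$, $(S_j^*-H_j)$. We claim that
\begin{equation}\label{twosided}
\|W_jf\|\le C2^{\gamma j/2}\|L^{1/2}f\|,\qquad\|L^{1/2}W_jf\|\le C2^{-\gamma j/2}\|f\|.
\end{equation}
For any contraction $U$ we have
$$\max\big(\|Ug-g\|^2,\|U^*g-g\|^2\big)\le\langle(2I-U-U^*)g,g\rangle\le2\|g\|\,\|Ug-g\|.$$
The cancellation of $K$ gives $T_j=\int_{\Sigma_j}K(t)(U_t-I)\,dt$. So the left inequality proves the first bound in \eqref{twosided} for $T_j$, $S_j-I$ and their adjoints. Next let $g$ be one of $T_jf$, $T_j^*f$, $S_jf$, $S_j^*f$. The right inequality and Proposition \ref{smoothing} give
$$\langle Lg,g\rangle\le C\sum_i2^{-\gamma i}\min(1,2^{2\gamma(i-j)})\|f\|^2\le C2^{-\gamma j}\|f\|^2.$$
The spectral theorem gives the first bound for $I-H_j$ and the second for $H_j$. This proves \eqref{twosided}.

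Put $\chi(a)=\min(a,1/a)^{1/2}$. From \eqref{twosided} for $W_j$ and $W_j^*$, and the spectral theorem,
\begin{equation}\label{ortho}
\|W_jQ_{j,a}\|+\|Q_{j,a}W_j\|\le C\chi(a).
\end{equation}
The integral $\int_0^\infty Q_{j,a}^2\,da/a$ is a fixed positive multiple of the projection onto $(\ker L)^\perp$, and both $W_j$ and $W_j^*$ vanish on $\ker L$. So, for any signs $\epsilon_j$,
\begin{equation}\label{reproduce}
\Big\langle\sum_j\epsilon_jW_jf,g\Big\rangle=c\int_0^\infty\!\!\int_0^\infty\sum_j\epsilon_j\big\langle(Q_{j,b}W_jQ_{j,a})Q_{j,a}f,\,Q_{j,b}g\big\rangle\frac{da\,db}{ab}.
\end{equation}

Call $p\in(1,2]$ \emph{admissible} if, for each of the four sequences, the map
\begin{equation}\label{vector}
(f_j)\mapsto(Q_{j,b}W_jQ_{j,a}f_j)
\end{equation}
has norm at most $C(\chi(a)\chi(b))^c$ on $L^p(\ell^2)$. By \eqref{ortho}, $2$ is admissible. If $p$ is admissible, then \eqref{square}, \eqref{reproduce} and Khintchine's inequality give
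\begin{equation}\label{uncond}
\Big\|\sum_j\epsilon_jW_jf\Big\|_p+\Big\|\Big(\sum_j|W_jf|^2\Big)^{1/2}\Big\|_p\le C\|f\|_p.
\end{equation}
With the maximal theorem for $H_j$, this bounds $\sup_jS_j|f|$ and $\sup_jS_j^*|f|$ on $L^p$. We have $|T_jf|\le CS_j|f|$, and similarly for the adjoints. Hence \eqref{vector} is uniformly bounded on $L^p(\ell^\infty)$. It is also uniformly bounded on $L^1(\ell^1)$. It is therefore uniformly bounded on $L^{p_1}(\ell^2)$, where $1/p_1=(1+1/p)/2$. Interpolation with $L^2(\ell^2)$ shows that every exponent in $(p_1,2]$ is admissible.

By iteration, every $p\in(1,2]$ is admissible. By duality, \eqref{uncond} holds for all $1<p<\infty$. This proves the bound for $\sup_jS_j|f|$.

For the truncations, write
$$\sum_{j>i}T_j=H_i\sum_jT_j+\sum_{j>i}(I-H_i)T_j-\sum_{j\le i}H_iT_j.$$
The supremum in $i$ of the first term is controlled by \eqref{uncond} and the maximal theorem. Each of the other two terms, applied to $f$, is at most
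$$\sum_{l\ge0}\Big(\sum_j|W_j^lf|^2\Big)^{1/2},\qquad\text{where }W_j^l=(I-H_{j-l})T_j\ \text{ or }\ W_j^l=H_{j+l}T_j.$$
By \eqref{twosided}, $\|W_j^l\|\le C2^{-\gamma l/2}$. Thus $\|W_j^lQ_{j,a}\|\le C\min(2^{-\gamma l/2},\chi(a))$. Inserting $\int_0^\infty Q_{j,a}^2\,da/a$ and using \eqref{square}, we see that the $l$-th square function has $L^2$ norm at most $C2^{-cl}\|f\|$.

The maps $(f_j)\mapsto(H_{j\pm l}f_j)$ are uniformly bounded on $L^p(\ell^2)$ for $1<p<\infty$, by the interpolation just used and duality. So, by \eqref{uncond}, the square functions are uniformly bounded on every such $L^p$. One more interpolation gives geometric decay in $l$ on $L^p$, and we can sum.
\end{proof}

\begin{proof}[Proof of the Theorem]
We have the pointwise bounds
$$Mf\le C\sup_jS_j|f|+C\mathcal Rf,\qquad T^\sharp f\le\sup_{i<i'}\Big|\sum_{i<j\le i'}T_jf\Big|+\mathcal Rf+CMf.$$
Thus (iii) follows from Propositions \ref{remainder} and \ref{LP}. Part (ii) follows from (iii) and Lemma \ref{thin}(i), on choosing $1+\mu<q<p$.

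For (i), suppose first that $k=1$. Let $\kappa(x)=|v_d(x)|^{-1/d}$ where $v_d(x)\ne0$, and $\kappa(x)=1$ elsewhere. The map $\Gamma(x,\kappa(x)t)$ has tame coefficients, and it has the same maximal function as $\Gamma$. Its coefficient of $t^d$ takes values in $S^{n-1}\cup\{0\}$, so this coefficient has zero Jacobian almost everywhere. Hence the new $J$ has degree at most $nd-1$ in $t$. By (ii), $M$ is bounded for $p>nd$.

For general $k$, polar coordinates dominate $M$ by an average, over $\theta\in S^{k-1}$, of the maximal functions along the curves $\tau\mapsto\Gamma(x,\tau\theta)$. So the $A_r$ are uniformly bounded on $L^q$ for every $q>nd$, and (iii) gives \eqref{main}. The sharpness was shown in Section \ref{sharp}.
\end{proof}

We end with the proof that was deferred.

\begin{proof}[Proof of Lemma \ref{regular}]
First let $g$ be holomorphic in the disc $|z|<4$ of $\C$ and satisfy an equation \eqref{algebraic} of bounded degree. Let $\mathcal Z$ be the set of zeros of the nonzero $a_i$. Choose a circle $|z|=R$, with $2\le R\le3$, at distance at least $c$ from $\mathcal Z$. Let $0<\eta<1$, and let $\tau\in[-1,1]$ satisfy $|\tau-\operatorname{Re}\zeta|\ge\eta$ for all $\zeta\in\mathcal Z$. This excludes a set of measure at most $C\eta$. Apply \eqref{harnack}, with $\kappa=C\eta^{-C}$, to the union of the circle and a vertical segment joining it to $\tau$. By the maximum principle,
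\begin{equation}\label{onevar}
|g(\tau)|\ge c\eta^C\max_{|z|\le2}|g(z)|.
\end{equation}

Now let $g$ be regular on $I$. Its restriction to any segment in $I$ is tame. So its extension to the corresponding complex line satisfies an equation of bounded degree. Let $|g|$ attain its maximum over $I$ at $s_0$. Apply \eqref{onevar} to $g(s_0+z\theta\diam I)$ for each unit vector $\theta$ pointing into $I$, and integrate in polar coordinates. This gives the first inequality of the lemma. For the second, apply \eqref{onevar}, with a fixed small $\eta$, on the lines through $I$ parallel to the axes, and use Cauchy's estimate.
\end{proof}

\end{document}
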